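\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\M{{\mathcal M}}
\def\O{{\mathcal O}}
\def\SS{{\mathcal S}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\ZZ{{\mathcal Z}}
\def\dlog{\operatorname{dlog}}
\def\ord{\operatorname{ord}}
\def\tr{\operatorname{tr}}
\def\Br{\operatorname{Br}}
\def\sgn{\operatorname{sgn}}
\def\ga#1{\langle #1\rangle}

\begin{document}

\title[Character varieties and cluster structures]{Character varieties with repeated eigenvalues and cluster structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the variety of local systems on a punctured surface of positive genus whose local monodromies lie in generic semisimple conjugacy classes with arbitrary eigenvalue multiplicities. We prove that it has a cluster structure compatible with the Goldman form if and only if the multiplicities are coprime or the variety is a two-dimensional torus. In the coprime case it follows that the variety is rational and log Calabi--Yau, and that its dual boundary complex is a homotopy sphere.
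\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The search for a cluster structure on a Poisson variety usually begins with one chart in which the bracket is log-canonical \cite{GSVb}. Gekhtman, Shapiro and Vainshtein \cite{GSV} found such charts for the Drinfeld double of $GL_n$ and for the set $GL_n^\dag$ of matrices with nonzero trailing principal minors. They observed that their structure descends to the intersection of $SL_n^\dag$ with a generic conjugacy class, as Gaiotto had suggested \cite[Remark~3.9]{GSV}. That suggestion belongs to a wider expectation \cite{GMN}: moduli spaces of local systems with prescribed local monodromies, and Coulomb branches more generally, should have cluster coordinates. For Coulomb branches of quiver gauge theories without loops this was proved by Schrader and Shapiro \cite{ScSh}.

For character varieties of punctured surfaces, the general constructions known to us start from a full flag of invariant subspaces at a puncture. The coordinates of Fock and Goncharov \cite{FG} use such a flag at every puncture. Mellit \cite{Mel} and Su \cite{Su} obtained cell decompositions, with an open torus, when at least one local monodromy has distinct eigenvalues. If every local monodromy has a repeated eigenvalue, there is no distinguished full flag, and these methods do not apply. The noncommutative coordinates of Goncharov and Kontsevich \cite{GK} allow eigenspaces of one common dimension.

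In this paper we settle the question in positive genus for all multiplicities. Let $h$ be their greatest common divisor. We show that the character variety contains, as an open subset, a twisted character variety of rank $h$ of a closed surface. This is a counterpart of Schofield's birational classification of quiver moduli \cite{Scho}. For $h=1$ the open subset is a torus, and it generates a cluster structure. For $h>1$ no cluster structure exists, apart from one trivial case. As an application we prove, for $h=1$, the conjecture of Katzarkov, Noll, Pandit and Simpson \cite{KNPS,Sim} that the dual boundary complex of a character variety is a homotopy sphere. The most general earlier case known to us is that of \cite{Su}, which needs a puncture with distinct eigenvalues.

The missing flag comes from a handle. An eigenspace of dimension $r$ in $\C^n$, together with the monodromy along a nonseparating curve, generically determines a flag with steps of size $\gcd(r,n)$. For $r=1$ this is the Krylov flag behind the initial cluster of \cite{GSV}. Passing to the graded pieces of the flag gives local systems of smaller rank on a surface of larger genus, and the step can be repeated as in the Euclidean algorithm. The intersections of conjugacy classes with block versions of $GL_n^\dag$ are what make the induction close.

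Section~\ref{prelim} fixes definitions. Section~\ref{main} states the results and reduces the first of them to a single inductive step. Section~\ref{tori} is independent of the rest and shows that one log-canonical open torus determines a cluster structure. The inductive step is proved in Section~\ref{step}, and the remaining results in Section~\ref{cluster}. Two facts about block matrices are deferred to Section~\ref{aux}.

\section{Preliminaries}\label{prelim}

\subsection{Cluster structures}
Let $T$ be a complex torus with characters $x^\chi$. We call a nondegenerate 2-form $\omega$ on $T$ \emph{log-canonical} if it is a rational linear combination of the forms $\dlog x^\chi\wedge\dlog x^{\chi'}$. It can be viewed as a skew-symmetric form on cocharacters. For a primitive cocharacter $v$, let $\gamma(v)$ be the primitive character that is a positive multiple of $\omega(v,\cdot)$.

A \emph{seed} consists of $(T,\omega)$ and finitely many pairs $(v_j,y_j)$, where $v_j$ is a primitive cocharacter and $y_j=c_jx^{\gamma(v_j)}$ with $c_j\in\C^*$. Its exchange matrix $b_{jk}=(\gamma(v_j),v_k)$ is skew-symmetrizable. The \emph{mutation} in direction $k$ produces the torus $T'$ with the same function field and characters
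\begin{equation}\label{mutx}
x'^\chi=x^\chi(1+y_k)^{-(\chi,v_k)},
\end{equation}
together with the pairs $(v_k',y_k')=(-v_k,y_k^{-1})$ and, for $j\ne k$,
\begin{equation}\label{muty}
v_j'=v_j+\max(0,-b_{kj})v_k,\qquad y_j'=y_j\bigl(1+y_k^{-\sgn b_{jk}}\bigr)^{-b_{jk}}.
\end{equation}
The form $\omega$ has the same coefficients in the new characters.

A \emph{cluster structure} on a smooth affine symplectic variety $(\M,\omega)$ is a mutation class of seeds, with form $\omega$, whose tori are open subsets of $\M$ and cover it up to codimension two. The ring $\O(\M)$ is then the upper cluster algebra, that is, the intersection of the rings of Laurent polynomials of all seeds. This is the notion of cluster variety of \cite{GHK,HK}. The $y_j$ are cluster $\X$-coordinates restricted to a symplectic leaf, so they may be multiplicatively dependent. Mutating at once all pairs with the same $v_j$ gives a polynomial exchange relation of the kind used in \cite{GSV}.

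\subsection{Character varieties}
Let $C_1,\dots,C_l$, $l\ge1$, be semisimple conjugacy classes in $GL_n$. They are \emph{generic} if $\prod_j\det C_j=1$ and if, for $0<n'<n$, no choice of $n'$ eigenvalues from each class (counted with multiplicity) has total product $1$. For generic classes and $g\ge1$ put
\[
\M=\Bigl\{(A_i,B_i,X_j)\in GL_n^{2g}\times\prod_jC_j:\ \prod_{i=1}^g[A_i,B_i]\prod_{j=1}^lX_j=1\Bigr\}\Big/PGL_n .
\]
The action is free, and $\M$ is a smooth connected affine variety of dimension
\[
d=(2g-2)n^2+\sum_j\dim C_j+2,
\]
see \cite{HLRV1,HLRV2}. When the only class is the scalar $\zeta^{-1}$, with $\zeta$ a primitive $n$th root of unity, $\M$ is called a \emph{twisted character variety of the closed surface} of genus $g$.

The Goldman symplectic form on $\M$ is given by the following formula \cite{AMM,Mel}. Write $X_j=P_j\Lambda_jP_j^{-1}$ with $\Lambda_j$ constant. The defining relation becomes a word $f_1\cdots f_q=1$ in the letters $A_i^{\pm1},B_i^{\pm1},P_j^{\pm1},\Lambda_j$, and, up to normalization,
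\begin{equation}\label{goldman}
\omega=\sum_{p=2}^q c(f_1\cdots f_{p-1},f_p),\qquad c(f,f')=\tr\bigl(f^{-1}df\wedge df'\,f'^{-1}\bigr).
\end{equation}

\subsection{Spaces, fusion and Gauss factorization}
A \emph{space} with \emph{slots} $V_1,\dots,V_k$ is a variety $\Y$ with an action of $\prod GL(V_i)$ and an equivariant \emph{moment map} $(\mu_1,\dots,\mu_k):\Y\to\prod GL(V_i)$. This is a quasi-Hamiltonian space \cite{AMM} with the 2-form forgotten. Examples are conjugacy classes and, in particular, \emph{scalars}.

A further example is a \emph{surface space}: the variety of local systems of a fixed rank on a compact oriented surface, framed at one base point on each boundary circle. Its moment map consists of the boundary monodromies. The \emph{annulus} is the surface space of pairs of invertible matrices $(x,M)$ with $\mu_1=M$ and $\mu_2=x^{-1}M^{-1}x$.

To \emph{fuse} two equal slots is to restrict the action to the diagonal and replace $\mu_1,\mu_2$ by $\mu_1\mu_2$. The order does not matter, since acting by $\mu_1$ in the second slot identifies the two results. A \emph{fusion} of several spaces is their product with some slots fused. Fusing the two slots of an annulus gives a pair of matrices whose moment map is a commutator; we call this a \emph{handle}. We write $\Y'\prec\Y$ if $\dim\Y'=\dim\Y$ and there is an injective equivariant morphism $\Y'\to\Y$ that preserves moment maps.

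For a decomposition $V=V_1\oplus\dots\oplus V_k$, let $L\subset GL(V)$ be the block diagonal subgroup, $U_\pm$ the upper and lower block unitriangular subgroups, and $B_\pm=LU_\pm$. For $X\in U_+LU_-$ we write
\[
X=u_+\ga Xu_-,\qquad \ga X=(\ga X_1,\dots,\ga X_k)\in L .
\]
Thus $\ga X_k$ is the last diagonal block of $X$, and the other components are computed in the same way from its Schur complement. If $V$ is a slot of $\Y$ with moment map $\mu$, then $\Y^\flat$ denotes the open subset where $\mu\in U_+LU_-$. It is a space in which the slot $V$ is replaced by $V_1,\dots,V_k$, with moment map $\ga\mu$. Applying this operation again, to subdivisions of the blocks, is the same as applying it once to the finer decomposition.

\section{Main results}\label{main}

\subsection{Statement of main results}
Let $\M$ be a character variety of genus $g\ge1$ with generic semisimple classes. Let $h$ be the greatest common divisor of the multiplicities of all eigenvalues of all the classes.

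\begin{theorem}\label{reduction}
The variety $\M$ has a dense open subset isomorphic to a twisted character variety of rank $h$ of the closed surface of genus $g'$, where $(2g'-2)h^2=d-2$. In particular, if $h=1$, then $\M$ contains an open torus $(\C^*)^d$.
\end{theorem}

\begin{theorem}\label{structure}
{\rm(i)} If $h=1$, then $(\M,\omega)$ has a cluster structure.

{\rm(ii)} If $h>1$ and $d>2$, then $\M$ contains no open torus, and hence has no cluster structure.
\end{theorem}

The remaining case $d=2$ occurs only when $g=1$ and all classes are scalar. Then $\M$ is itself a torus.

\begin{corollary}\label{sphere}
If $h=1$, then $\M$ is rational. Moreover, $\M=X\setminus D$ for a projective dlt pair $(X,D)$ with $K_X+D\sim0$. The dual complex of the boundary in any simple normal crossing compactification of $\M$ is homotopy equivalent to $S^{d-1}$.
\end{corollary}

\begin{remark}
The proof needs one handle to start, and we make no claim in genus zero. The torus in Theorem~\ref{reduction} is constructed explicitly. The exchange matrix is determined by the divisors outside this torus, but we do not compute it.
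\end{remark}

\subsection{The outline of the proof}
We enlarge the class of varieties under consideration. A \emph{datum} of rank $n$ and genus $g$ consists of a scalar $\zeta\in\C^*$ and a possibly empty family of semisimple classes $C_j\subset GL_{k_jn}$. We cut these matrices into $n\times n$ blocks and put
\[
\ZZ=\Bigl\{(A_i,B_i,X_j)\in GL_n^{2g}\times\prod_jC_j^\flat:\ \prod_i[A_i,B_i]\prod_j\prod_{s=1}^{k_j}\ga{X_j}_s=\zeta\Bigr\}.
\]
The group $GL_n$ acts by simultaneous conjugation of all blocks. The datum is \emph{balanced} if $\zeta^n=\prod_j\det C_j$. Its \emph{virtual dimension} is $(2g-2)n^2+\sum_j\dim C_j+2$.

\begin{theorem}\label{removal}
Consider a balanced datum of rank $n$ and positive genus. Let $\xi$ be an eigenvalue of $C_1$ of multiplicity $\rho$, and let $C_1'$ be the class obtained by deleting all copies of $\xi$. Then there is a balanced datum of rank $e=\gcd(n,\rho)$ and positive genus, with classes $C_1',C_2,\dots,C_l$ and the same virtual dimension, and a morphism $\ZZ'\to\ZZ$ with the following properties. It is equivariant for the diagonal embedding $GL_e\to GL_n$, and it maps distinct $GL_e$-orbits to distinct $GL_n$-orbits.
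\end{theorem}

\begin{proof}[Proof of Theorem~\ref{reduction}]
The variety $\M$ comes from a balanced datum with $\zeta=1$ and all $k_j=1$. Apply Theorem~\ref{removal} until no eigenvalues remain. We arrive at
\[
\ZZ'=\Bigl\{(A_i,B_i)\in GL_h^{2g'}:\ \prod_i[A_i,B_i]=\zeta\Bigr\},\qquad \zeta^h=1,\quad g'\ge1,
\]
with $(2g'-2)h^2+2=d$. If $\zeta$ had order less than $h$, then $\ZZ'$ would contain a direct sum of solutions of smaller rank. Its image in $\ZZ$ would have a nonscalar stabilizer, which is impossible. So $\M'=\ZZ'/PGL_h$ is a twisted character variety. The induced morphism $\M'\to\M$ is injective, and both varieties are smooth and connected of dimension $d$. By Zariski's main theorem it is an open immersion.
\end{proof}

Theorem~\ref{removal} says nothing about symplectic forms, and we do not have to follow them through the induction. In Section~\ref{form} we show that $\omega$ is log-canonical on every open torus in $\M$. Theorem~\ref{structure}(i) then follows from the general result of Section~\ref{tori}. The obstruction in Theorem~\ref{structure}(ii) is a Brauer class of order $h$.

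\section{Open tori in affine symplectic varieties}\label{tori}

The argument of this section is modeled on the description of cluster varieties as blow-ups of toric varieties \cite{GHK,HK}.

\begin{theorem}\label{onetorus}
Let $(\M,\omega)$ be a smooth connected affine symplectic variety, and let $T\subset\M$ be an open torus on which $\omega$ is log-canonical. Then $T$ is the torus of a seed in a cluster structure on $\M$.
\end{theorem}

Since $T$ is affine, $\M\setminus T$ is a union of prime divisors.

\begin{lemma}\label{divisor}
Let $E$ be a component of $\M\setminus T$. There are a primitive cocharacter $v$ and a function $y=cx^{\gamma(v)}$ such that $\ord_Ex^\chi=(\chi,v)$ and $y|_E=-1$. The torus $T'$ with characters $x^\chi(1+y)^{-(\chi,v)}$ is an open subset of $\M$, and $T'\setminus T$ is dense in $E$. In particular, $E$ is determined by $(v,y)$.
\end{lemma}

\begin{proof}
The cocharacter $\chi\mapsto\ord_Ex^\chi$ is nonzero, since otherwise the generic point of $E$ would lie in $T$. Write it as $kv$, with $v$ primitive and $k\ge1$. Choose coordinates $x,y,z_3,\dots,z_d$ on $T$ such that $y=x^{\gamma(v)}$ and $v$ pairs to $1$ with $x$ and to $0$ with the others. Then $\omega$ is a nonzero multiple of $\dlog x\wedge\dlog y$ plus terms in $y$ and $z$ only, and these terms are regular along $E$. The residue of $\omega$ along $E$ vanishes, so $y$ is constant on $E$. We rescale $y$ so that this constant is $-1$.

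Up to a constant, the volume form $\omega^{d/2}$ equals
\[
\frac{1+y}{y}\,\dlog x\wedge\dlog(1+y)\wedge\dlog z_3\wedge\dots\wedge\dlog z_d .
\]
A wedge product of logarithmic differentials has at most a simple pole along $E$, and $\omega^{d/2}$ has no zeros. Hence $\ord_E(1+y)=1$, and $x_k=x/(1+y)^k$ is a unit along $E$. Since $\omega^{d/2}$ is a multiple of $\dlog x_k\wedge\dlog y\wedge\bigwedge_i\dlog z_i$, the birational map $(x_k,y,z)$ is \'etale at the generic point of $E$. It therefore identifies $E$ birationally with the divisor $y=-1$, which gives
\begin{equation}\label{val}
\ord_E\sum_jf_j(y,z)x^j=\min_j\bigl(\ord_{y=-1}f_j+kj\bigr).
\end{equation}

By \eqref{val}, a function $f\in\O(T)$ with $\ord_Ef\ge0$ is a Laurent polynomial in $x_1=x/(1+y)$, $y$ and $z$. We thus have a birational morphism $T'\to\M$. It preserves the volume form, so it is \'etale, and hence an open immersion.

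The divisor $y=-1$ of $T'$ is dense in a component $E'$ of $\M\setminus T$, and $\ord_{E'}$ is given by \eqref{val} with $k=1$. For $f\in\O(T)$, the inequality $\ord_Ef\ge0$ thus implies $\ord_{E'}f\ge0$. By the approximation theorem for the Krull domain $\O(\M)$, some rational function has $E'$ as its only polar divisor. Hence $E=E'$ and $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{onetorus}]
The components $E_j$ of $\M\setminus T$ give pairs $(v_j,y_j)$, and so a seed. By Lemma~\ref{divisor}, the adjacent tori are open in $\M$, and together with $T$ they cover $\M$ up to codimension two. The form $\omega$ is log-canonical on each of them. It remains to show that the seed attached in the same way to the $k$th adjacent torus $T'$ is the mutated seed, for then the argument can be iterated.

The components of $\M\setminus T'$ are the $E_j$ with $j\ne k$ and the closure of $\{y_k=-1\}\subset T$. By \eqref{mutx}, the last one gives the pair $(-v_k,y_k^{-1})$. For $j\ne k$ we claim that
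\[
\ord_{E_j}(1+y_k)=\min(0,b_{kj}).
\]
This is clear unless $b_{kj}=0$ and $y_k=-1$ on $E_j$. In that case $\gamma(v_k)=\pm\gamma(v_j)$, because only multiples of $\gamma(v_j)$ give characters constant on $E_j$. The plus sign gives $E_j=E_k$. The minus sign makes the cocharacter of $T'$ attached to $E_j$ equal to $-2v_k$, contrary to Lemma~\ref{divisor}. This proves the claim.

The claim gives the formula for $v_j'$ in \eqref{muty}. The function $y_j'$ in \eqref{muty} is a constant multiple of $x'^{\gamma(v_j')}$. It equals $-1$ on $E_j$, since $y_k^{-\sgn b_{jk}}$ vanishes there when $b_{jk}\ne0$.
\end{proof}

\section{Proof of Theorem~\ref{removal}}\label{step}

\subsection{Gluing and fusion}

\begin{lemma}\label{gluing}
Let $\Y$ be a space with $k$ slots of dimension $e$. Assume that it is a fusion of surface spaces, scalars, and spaces $C_j^\flat$ with blocks of size $e$. For each of the $k$ slots take a sphere with one hole for each slot fused into it, and glue the surfaces to the corresponding holes. If the result is connected of genus $g$, then
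\[
\mu^{-1}(1)\cong GL_e^k\times_{GL_e}\ZZ
\]
for a datum of rank $e$ and genus $g$ with classes $C_j$. Its virtual dimension is $\dim\Y-2ke^2+2$. It is balanced if $\prod_i\det\mu_i=1$ on $\Y$.
\end{lemma}

\begin{proof}
A point of $\mu^{-1}(1)$ is a local system on the glued surface, framed at $k$ points, together with elements of the $C_j^\flat$ that prescribe the monodromies around the remaining holes. Choose standard generators of the fundamental groupoid. Use the $k-1$ paths between the framed points to reduce the group to $GL_e$. Move each slot of each $C_j^\flat$ to the base point by acting in that slot with the holonomy of the chosen path. The only relation left is the equation of $\ZZ$, with all scalars collected in $\zeta$.

By an Euler characteristic count, the surface spaces have total dimension $(2k+2g-2)e^2$, which gives the virtual dimension. The last assertion follows by taking determinants.
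\end{proof}

The next two lemmas are familiar from Poisson--Lie moment maps and from Boalch's fission spaces \cite{Boa}.

\begin{lemma}\label{fusion}
Let $\Y$ have two slots equal to $V=V_1\oplus\dots\oplus V_k$. Let $\Y_1$ be obtained by applying $\flat$ to both slots and then fusing corresponding blocks. Let $\Y_2$ be obtained by first fusing and then applying $\flat$. Then $\Y_1\prec\Y_2$. This remains true if only $L$ acts in the first slot.
\end{lemma}

\begin{proof}
Given a point with $\mu_1=u_+\ga{\mu_1}u_-$, act on it by $u_-^{-1}$ in the second slot. This does not change $\mu_1$, so the map is injective. It is clearly $L$-equivariant. The product of the moment maps becomes $u_+\ga{\mu_1}\mu_2u_-$, which lies in $U_+\ga{\mu_1}\ga{\mu_2}U_-$.
\end{proof}

The \emph{edge} $\B(W,V)$ is the space of pairs of linear maps $\beta:V\to W$, $\gamma:W\to V$ with $1+\beta\gamma$ invertible \cite{VdB}. Its moment map is $1+\beta\gamma$ in the slot $W$ and $(1+\gamma\beta)^{-1}$ in the slot $V$.

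\begin{lemma}\label{edge}
If $V=V_1\oplus\dots\oplus V_k$ and $\dim V_i=\dim W$ for all $i$, then $\B(W,V)^\flat\succ\Y$ for a fusion $\Y$ of annuli.
\end{lemma}

\begin{proof}
Let $V=V'\oplus V''$, and split $\beta$ and $\gamma$ accordingly. The matrix $1+\gamma\beta$ lies in $U_-LU_+$ exactly when $1+\gamma'\beta'$ is invertible. Put $\tilde\beta=(1+\beta'\gamma')^{-1}\beta''$. The diagonal factor of $1+\gamma\beta$ is then $(1+\gamma'\beta',\,1+\gamma''\tilde\beta)$, and
\[
1+\beta\gamma=(1+\beta'\gamma')(1+\tilde\beta\gamma'').
\]
By induction, $\B(W,V)^\flat$ is a fusion of the edges $\B(W,V_i)$. The subset of $\B(W,V_i)$ where $\gamma$ is invertible is an annulus.
\end{proof}

\subsection{Networks and handles}\label{networks}
Cut $GL_{ke}$ into $e\times e$ blocks, and identify permutations with block permutation matrices. Let $w_0$ be the longest element of $S_k$. For $t\in GL_e$, let the following matrices act in the blocks $i,i+1$ and as the identity elsewhere:
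\begin{gather*}
\tau_i^-(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
\sigma_i^-(t)=\begin{pmatrix}0&-t^{-1}\\t&0\end{pmatrix},\\
\tau_i^+(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
\sigma_i^+(t)=\begin{pmatrix}0&t\\-t^{-1}&0\end{pmatrix}.
\end{gather*}
Fix reduced words $(i_1,\dots,i_p)$ and $(j_1,\dots,j_q)$ for $u,v\in S_k$, and fix $\varpi\in\{1,w_0\}$. A \emph{network} of type $(u,v,\varpi)$ is a matrix
\[
Z=D\,\tau^-_{i_1}(t_1)\cdots\tau^-_{i_p}(t_p)\,\tau^+_{j_1}(t_1')\cdots\tau^+_{j_q}(t_q')\,\varpi,\qquad D\in L .
\]
Its $p+q$ factors $\tau^\pm$ are called \emph{bridges}. We put
\[
Z^+=D\,\sigma^-_{i_1}(t_1)\cdots\sigma^-_{i_p}(t_p)\,\varpi,\qquad
Z^-=D\,\sigma^+_{j_1}(t_1')\cdots\sigma^+_{j_q}(t_q')\,\varpi .
\]
By Lemma~\ref{factor} below, the parameters are determined by $Z$, and
\begin{equation}\label{cells}
Z\in\begin{cases}
U_+Z^+U_+\cap U_-Z^-U_-&\text{if }\varpi=1,\\
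U_+Z^+U_-\cap U_-Z^-U_+&\text{if }\varpi=w_0.
\end{cases}
\end{equation}
The group $L$ acts on networks of a given type by conjugation. For two networks put
\[
\Phi(Z,Y)=Z^+(Y^-)^{-1}(Z^-)^{-1}Y^+ .
\]
The following is a version of the conjugate surface construction of \cite{GoKe}.

\begin{lemma}\label{surface}
Fix two types of networks for which $\Phi$ takes values in $L$. The variety of pairs $(Z,Y)$, with moment map $\Phi$, is a fusion of a surface space and scalars $\pm1$. After its $k$ boundary circles are capped, the surface has Euler characteristic equal to minus the total number of bridges.
\end{lemma}

\begin{proof}
Form a graph with $k$ base vertices. Each network contributes $k$ oriented wires joining base vertices according to $\varpi$. Each bridge contributes an edge between two adjacent wires, with two new trivalent vertices. A pair $(Z,Y)$ is the same as a local system of rank $e$ on this graph, framed at the base vertices.

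The blocks of $Z^+$ are, up to sign, the holonomies of the paths that follow the wires and cross every lower bridge they meet. The same holds for $Z^-$ and the upper bridges. Thus the blocks of $\Phi$ are, up to sign, the holonomies of $k$ closed paths, one based at each base vertex.

These paths traverse each edge exactly twice, in opposite directions. At a trivalent vertex they make all three possible turns. At a base vertex they make the four turns of a commutator, and these join the four half-edges into a single cycle. Hence the graph thickens to an oriented surface whose boundary circles are the $k$ paths. If there are $m$ bridges, the capped surface has $k+2m$ vertices, $2k+3m$ edges and $k$ faces, so its Euler characteristic is $-m$.
\end{proof}

\begin{lemma}\label{handle}
If $\Y$ is a handle of rank $ke$, then $\Y^\flat\succ\Y'$ for a fusion $\Y'$ of a surface space of rank $e$ and scalars.
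\end{lemma}

\begin{proof}
Take networks $Z,Y$ of type $(w_0,w_0,w_0)$. Each of them has $k^2e^2$ parameters, and $Z^\pm,Y^\pm\in L$. By \eqref{cells}, we can write $Y=u_+Y^+u_-=v_-Y^-v_+$ with $u_\pm,v_\pm\in U_\pm$. Define a point of the annulus by
\[
x=Y,\qquad M=u_+Zv_-^{-1}.
\]
This map is injective and $L$-equivariant. We have $\ga M=Z^+$ and
\[
x^{-1}Mx=u_-^{-1}(Y^+)^{-1}ZY^-v_+\in U_-(Y^+)^{-1}Z^-Y^-U_+ .
\]
Therefore $\ga M\ga{x^{-1}M^{-1}x}=\Phi(Z,Y)$. It remains to apply Lemmas~\ref{fusion} and~\ref{surface}.
\end{proof}

\subsection{Conjugacy classes}
Let $V=V_1\oplus\dots\oplus V_K$ with blocks of dimension $e$. For $I\subset\{1,\dots,K\}$, let $W$ be the sum of the blocks in $I$ and $W'$ the sum of the others. Fix $\xi\in\C^*$.

Let $\Y$ be a space with a slot $W'$, with moment map $\mu$ in this slot, and possibly with other slots. Denote by $\SS(\Y)$ the variety of triples $(\beta,\gamma,p)$, where $p\in\Y$, the map $\beta:W'\to W$ is strictly lower block triangular, and the map $\gamma:W\to W'$ is strictly upper block triangular. Here triangularity refers to the order $V_1,\dots,V_K$. Put
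\begin{equation}\label{M}
M=(1+\beta)\bigl(\xi\cdot1_W\oplus\mu(p)\bigr)(1+\gamma)=
\begin{pmatrix}\xi+\beta\mu\gamma&\beta\mu\\ \mu\gamma&\mu\end{pmatrix},
\end{equation}
where the last matrix is written with respect to $W\oplus W'$. The open subset $\SS(\Y)^\flat$ where $M\in U_+LU_-$ is a space with slots $V_1,\dots,V_K$ and moment map $\ga M$.

\begin{lemma}\label{class}
We have $\SS(\Y)^\flat\succ\Y'$ for a fusion $\Y'$ of $\Y^\flat$, annuli and scalars.
\end{lemma}

\begin{proof}
We use induction on $K$, for all $\Y$ at once.

Suppose $K\notin I$. Then $\beta$ has no $K$th column and $\gamma$ has no $K$th row. The last diagonal block of $M$ is that of $\mu$. Its Schur complement has the form \eqref{M}, with $\mu$ replaced by the Schur complement in $\mu$. So we apply the induction hypothesis to the space obtained from $\Y$ by splitting off the block $V_K$.

Suppose $K\in I$. Then the row $\beta_K:W'\to V_K$ and the column $\gamma_K:V_K\to W'$ are arbitrary. Put $\tilde\beta=\xi^{-1}\beta_K\mu$. The last diagonal block of $M$ is $\xi(1+\tilde\beta\gamma_K)$. Its Schur complement has the form \eqref{M}, with $\mu$ replaced by
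\[
\mu-\mu\gamma_K(1+\tilde\beta\gamma_K)^{-1}\tilde\beta=\mu(1+\gamma_K\tilde\beta)^{-1}.
\]
Apply the induction hypothesis to the fusion of $\Y$ with the edge $\B(V_K,W')$ and the scalar $\xi$, and then use Lemmas~\ref{fusion} and~\ref{edge}.
\end{proof}

\subsection{Cutting a handle}\label{cutting}
Let $n=ke$ and $k=a+b$, with $a,b\ge1$ coprime. Let $P\subset GL_n$ be the stabilizer of $V_1\oplus\dots\oplus V_a$ and $N$ its unipotent radical. Let $w\in S_k$ be the cycle $i\mapsto i+a \pmod k$. It has length $ab$, and $w_0ww_0=w^{-1}$.

Let $\X$ be a space with one slot $\C^n$ and moment map $\mu$. Suppose we are given an $L$-stable subvariety $\X_0\subset\X$ and an injective $L$-equivariant morphism $N\times\X_0\to\X$, $(\nu,p)\mapsto\nu*p$, such that
\begin{itemize}
\item[(a)] $\mu(\nu*p)=\nu\mu(p)$;
\item[(b)] any element of $GL_n$ that maps some point of $N*\X_0$ into $N*\X_0$ belongs to $P$.
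\end{itemize}
Let $\X_0^\flat$ be the subset of $\X_0$ where $\mu\in U_+LU_-$. Let $\ZZ_0$ be the variety of triples $(p,Z,Y)$, where $p\in\X_0^\flat$, $Z$ is a network of type $(w,w^{-1},1)$, $Y\in Lw_0$ is a network without bridges, and
\begin{equation}\label{newrel}
\ga{\mu(p)}\,\Phi(Z,Y)=1 .
\end{equation}

\begin{lemma}\label{cut}
There is an $L$-equivariant morphism
\[
\ZZ_0\to\bigl\{(p',A,B)\in\X\times GL_n^2:\ \mu(p')[A,B]=1\bigr\}
\]
that maps distinct $L$-orbits to distinct $GL_n$-orbits.
\end{lemma}

\begin{proof}
Write $\mu(p)=u_+\ga{\mu(p)}u_-$ and put $A=u_-^{-1}Z$. By \eqref{newrel},
\[
m:=\ga{\mu(p)}Z^+=Y^{-1}Z^-Y\in wL .
\]
By \eqref{cells}, the matrix $\mu(p)A=u_+\ga{\mu(p)}Z$ lies in $U_+mU_+$. Also $A\in U_-Z^-U_-$, so $Y^{-1}AY$ lies in $U_+mU_+$ as well. By Lemma~\ref{normal}(ii) below, there are unique $u\in U_+$ and $\nu\in N$, depending algebraically on the data, such that
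\[
uY^{-1}AYu^{-1}=\nu\mu(p)A .
\]
Put $B=uY^{-1}$ and $p'=\nu*p$. By (a) we have $BAB^{-1}=\mu(p')A$, which is the required relation. The map is $L$-equivariant. It is injective, because $p'$ determines $p$, then $A$ determines $Z$, and $B$ determines $Y$.

Suppose that $f\in GL_n$ maps one point of the image to another. We have to show that $f\in L$. By (b), $f\in P$. It conjugates the matrices $\mu(p')A$ of the two points, and both lie in $B_+wB_+$. By Lemma~\ref{normal}(ii), each of them is $U_+$-conjugate to an element of $NwL$. Lemma~\ref{normal}(i) now gives $f\in U_+LU_+=B_+$. Finally, $f$ conjugates the matrices $B$ of the two points, and both lie in $B_+w_0$. Hence $f\in w_0B_+w_0=B_-$, and so $f\in L$.
\end{proof}

\subsection{Removing an eigenvalue}
We now prove Theorem~\ref{removal}. Write $\rho=sn+r$ with $0\le r<n$, and put
\[
k=n/e,\qquad a=r/e,\qquad b=k-a .
\]
Call the given blocks of size $n$ \emph{coarse}, and subdivide them into \emph{fine} blocks of size $e$. The matrices in $C_1$ have $k_1$ coarse blocks. Let $I$ consist of all fine blocks in the last $s$ coarse blocks, together with the first $a$ fine blocks of the coarse block number $k_1-s$. Then $\dim W=\rho$, and we regard $C_1'$ as a class in $GL(W')$.

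For a point of $\SS(C_1')$, put $X=(1-\gamma)M$, with $M$ as in \eqref{M}. Since $(1-\gamma)^{-1}=1+\gamma$, the matrix $X$ lies in $C_1$, and its $\xi$-eigenspace is $(1-\gamma)W$. The matrix $1-\gamma$ is upper unitriangular with respect to both the coarse and the fine blocks. Hence $X$ and $M$ have the same diagonal Gauss factors, for either decomposition.

\emph{The case $r=0$.} Here $e=n$, and $\beta$, $\gamma$ are arbitrary linear maps. The map $\SS(C_1')\to C_1$ is injective, and the dimensions agree. So $C_1^\flat\succ\SS(C_1')^\flat$, and Lemmas~\ref{class} and~\ref{gluing} give the required datum. The genus does not decrease.

\emph{The case $r>0$.} Here $a,b\ge1$ are coprime. Embed the group $N$ of Section~\ref{cutting} in the coarse block $k_1-s$. Its Lie algebra consists of exactly those maps $W'\to W$ that are upper triangular. The map
\[
N\times\SS(C_1')\to C_1,\qquad \nu*X=(1-\gamma)\nu M,
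\]
is therefore injective, and $\dim\SS(C_1')=\dim C_1-2\dim N$. Passing from $X$ to $\nu*X$ multiplies the coarse Gauss factor number $k_1-s$ on the left by $\nu$ and leaves the other factors unchanged.

Intersect the $\xi$-eigenspace of $\nu*X$ with the sum of the first $k_1-s$ coarse blocks, and project to the last of these blocks. The result is always the sum of its first $a$ fine blocks. So a simultaneous conjugation of all coarse blocks that maps one matrix $\nu*X$ to another is given by an element of $P$.

Let $\X$ be the fusion, into a single slot, of all the spaces $C_j^\flat$, the scalar $\zeta^{-1}$, and $g-1$ handles. Put the slot number $k_1-s$ of $C_1^\flat$ first. Then $\ZZ$ is isomorphic to the target in Lemma~\ref{cut}. Let $\X_0\subset\X$ be the subvariety where the element of $C_1$ comes from $\SS(C_1')$. We have just verified conditions (a) and (b), so Lemma~\ref{cut} gives a morphism $\ZZ_0\to\ZZ$.

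The variety $\X_0$ is stable under $L$ in the first slot and under $GL_n$ in each of the other slots. Indeed, every other coarse block of $C_1$ lies either in $W$ or in $W'$. Apply Lemma~\ref{fusion} repeatedly, then Lemma~\ref{handle} to the handles, and Lemma~\ref{class} to $\SS(C_1')$. We obtain $\X_0^\flat\succ\Y_0$, where $\Y_0$ is a fusion of surface spaces of rank $e$, scalars, and the spaces $(C_1')^\flat,C_2^\flat,\dots,C_l^\flat$ taken with fine blocks.

Let $\Y$ be the fusion of $\Y_0$ with the space of pairs $(Z,Y)$ from \eqref{newrel}. The preimage of $1$ under its moment map injects $L$-equivariantly into $\ZZ_0$. The surface that Lemma~\ref{surface} attaches to $(Z,Y)$ is connected, since every simple reflection occurs in a reduced word for the cycle $w$. It has $2ab$ bridges, and hence genus $ab+1$. It meets all $k$ slots. So the glued surface of $\Y$ is connected of positive genus, and Lemma~\ref{gluing} gives a datum of rank $e$ and the required morphism $\ZZ'\to\ZZ$.

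Since $\dim N=abe^2$, the new virtual dimension is
\[
(\dim\X-2abe^2)+(2ke^2+2abe^2)-2ke^2+2=\dim\X+2,
\]
which is the old one. Finally, $\det\mu=1$ on $\X$ and $\det\Phi=1$, so the new datum is balanced. \qed

\section{Proof of Theorem~\ref{structure} and Corollary~\ref{sphere}}\label{cluster}

\subsection{The symplectic form on an open torus}\label{form}
The relation between $\omega$ and $K_2$ goes back to \cite{FG}. We need it for arbitrary classes.

\begin{lemma}\label{dlog}
Over a finite extension $F$ of $\C(\M)$, the form $\omega$ is a sum of forms $\dlog f\wedge\dlog f'$ with $f,f'\in F^*$.
\end{lemma}

\begin{proof}
Choose $F$ so that the matrices $A_i,B_i,P_j$ are defined over it. The function $c$ in \eqref{goldman} is a 2-cocycle on the stable group $GL(F)$ with values in $\Omega^2_{F/\C}$. It vanishes on pairs $(f,f^{-1})$ and on pairs of constant matrices.

Formula \eqref{goldman} is the value of $c$ on a 2-chain in the normalized bar complex with boundary $\sum_p[f_p]$. Subtracting the chains $[f|f^{-1}]$ for $f=A_i,B_i,P_j$ changes the boundary to $\sum_j[\Lambda_j]$. Since $\prod\det\Lambda_j=1$, this sum bounds a chain in $GL(\C)$. So $\omega$ is the value of $c$ on a 2-cycle.

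We have $H_2(GL(F),\mathbb Z)=K_2(F)\oplus\bigwedge^2F^*$, and $K_2(F)$ is generated by Steinberg symbols \cite{Mil}. Hence $H_2$ is generated by the cycles $[f|f']-[f'|f]$ with $f,f'$ diagonal. On such a cycle $c$ takes the value $2\sum_i\dlog f_{ii}\wedge\dlog f'_{ii}$.
\end{proof}

Let $T\subset\M$ be an open torus with coordinates $x_1,\dots,x_d$, and let
\[
\K=\C((x_1))\cdots((x_d))\supset\C(\M).
\]
Every finite extension of $\K$ embeds in a field of the same form with variables $x_i^{1/m}$. In such a field, let $\mathfrak o$ be the ring of the valuation of rank $d$ and $\mathfrak m$ its maximal ideal. We expand differentials in the basis $\dlog x_i$. Then
\begin{equation}\label{bounded}
\begin{aligned}
&\dlog f\text{ has coefficients in }\mathbb Q+\mathfrak m&&\text{for }f\ne0,\\
&df\text{ has coefficients in }\mathfrak m&&\text{for }f\in\mathfrak o .
\end{aligned}
\end{equation}

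\begin{lemma}\label{logcan}
The form $\omega$ is log-canonical on every open torus $T\subset\M$.
\end{lemma}

\begin{proof}
The coefficients of $\omega$ in the basis $\dlog x_i\wedge\dlog x_j$ are Laurent polynomials. By Lemma~\ref{dlog} and \eqref{bounded}, they lie in $\mathbb Q+\mathfrak m$. The same is true after all $x_i$ are replaced by their inverses, which reverses the order of monomials. So they are rational constants.
\end{proof}

Theorem~\ref{structure}(i) now follows from Theorem~\ref{reduction}, Lemma~\ref{logcan} and Theorem~\ref{onetorus}.

\subsection{The case $h>1$}
Let $\M'=\ZZ'/PGL_h\subset\M$ be the open subset constructed in Theorem~\ref{reduction}. Since $d>2$, we have $g'\ge2$. The $PGL_h$-torsor $\ZZ'\to\M'$ defines an Azumaya algebra $\A$ of degree $h$, of which the $A_i$ and $B_i$ are sections. The morphism $\ZZ'\to\ZZ$ is equivariant for the diagonal embedding. So the class of $\A$ is the restriction of the class $\alpha\in\Br(\M)$ of the $PGL_n$-torsor $\ZZ\to\M$.

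Consider the subvariety of $\M'$ where $A_i=B_i=1$ for $i>1$. It is a torus with coordinates given by the scalars $A_1^h$ and $B_1^h$. Over it, $\A$ is the symbol algebra of these coordinates, which has order $h$ in the Brauer group. The Brauer group of a smooth variety injects into that of its function field. Hence $\alpha$ has order exactly $h$ over $\C(\M)$.

Suppose that $T\subset\M$ is an open torus. The symbols of pairs of coordinates identify both $\Br(T)$ and $\Br(\K)$ with $(\mathbb Q/\mathbb Z)^{d(d-1)/2}$; for the torus see \cite{Mag}. So $\alpha$ still has order $h$ over $\K$, and $\A\otimes\K$ is a division algebra. The eigenvalues of any of its elements are conjugate over $\K$. As $\K$ is henselian, they have the same valuation.

Let $\M_1$ be the analog of $\M'$ in which all matrices have determinant $1$. It is a smooth affine variety of dimension $(2g'-2)(h^2-1)>0$. Scaling the $2g'$ matrices gives a finite \'etale map
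\[
\M_1\times(\C^*)^{2g'}\to\M'.
\]
Over a finite extension of $\K$, lift the generic point of $\M'$ to this cover. In the resulting point of $\M_1$, all eigenvalues of all words in the matrices have valuation zero. Traces of words generate $\O(\M_1)$ \cite{Pro}, so every regular function on $\M_1$ takes a value in $\mathfrak o$.

By Lemma~\ref{dlog}, the pullback of $\omega^{d/2}$ to the cover has at most simple poles where a coordinate $t_i$ of $(\C^*)^{2g'}$ is $0$ or $\infty$. It therefore equals $\eta\wedge\bigwedge_i\dlog t_i$ for a regular form $\eta$ of positive degree on $\M_1$. By \eqref{bounded}, the ratio of $\omega^{d/2}$ to $\bigwedge_i\dlog x_i$ lies in $\mathfrak m$. But by Lemma~\ref{logcan} this ratio is a nonzero constant. The contradiction proves Theorem~\ref{structure}(ii).

\subsection{Compactification}
We use three known results.
\begin{itemize}
\item If $(X,D)$ is a projective $\mathbb Q$-factorial dlt pair and $K_X+D$ has numerical dimension zero, then a minimal model program for $(X,D)$ terminates in a minimal model \cite{Gon}.
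\item Crepant birational proper dlt pairs have homeomorphic dual complexes \cite{dFKX}.
\item The dual complex of a dlt pair $(X,D)$ with $D$ reduced is homotopy equivalent to that of the preimage of $D$ in a log resolution \cite{dFKX}.
\end{itemize}

Let $h=1$, and let $T\subset\M$ be an open torus. Rationality is then clear. The form $\Omega=\omega^{d/2}$ is a multiple of $\bigwedge_i\dlog x_i$, and it has no zeros on $\M$. On a projective compactification $(X_1,D_1)$ of $\M$ with simple normal crossing boundary, the divisor
\[
F=\operatorname{div}\Omega+D_1\sim K_{X_1}+D_1
\]
is therefore effective and supported on $D_1$.

Take a simple normal crossing compactification $(X_2,D_2)$ of $T$ that dominates $X_1$ and a smooth projective toric compactification of $T$. The pullback of $F$ is at most $\operatorname{div}\Omega+D_2$, which is effective and exceptional over the toric variety. So $F$ has numerical dimension zero.

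Let $(X,D)$ be a minimal model of $(X_1,D_1)$. The image of $F$ on it is effective, nef and of numerical dimension zero, so it vanishes. Every step of the program is an isomorphism away from the support of $F$. Hence $\M$ is open in $X$, and since $\M$ is affine, $\M=X\setminus D$.

We now have $\operatorname{div}\Omega+D=0$, so $(X,D)$ is crepant birational to the toric pair. Its dual complex is therefore a sphere $S^{d-1}$. The homotopy type of the dual complex does not depend on the simple normal crossing compactification of $\M$. The third result above now completes the proof of Corollary~\ref{sphere}.

\section{Auxiliary results from matrix theory}\label{aux}

\subsection{A normal form}
We keep the notation of Section~\ref{cutting}. For $a=1$ the next lemma is a variant of the normal form in \cite[Lemma~8.2]{GSV}. It is related to the cross-sections of \cite{HL}, and its combinatorics is that of the generalized Cremmer--Gervais triples and Frobenius parabolic subalgebras \cite{GG}.

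\begin{lemma}\label{normal}
{\rm(i)} If $p\in P$, $m,m'\in wL$ and $pmp^{-1}\in Nm'$, then $p\in L$.

{\rm(ii)} For $m\in wL$, conjugation gives a simply transitive action of $U_+$ on $N\backslash U_+mU_+$. The resulting map $U_+\times wL\to N\backslash B_+wB_+$ is an isomorphism of varieties.
\end{lemma}

\begin{proof}
(i) The matrix $p'=m'pm^{-1}$ lies in $Np$. So it lies in $P$ and has the same two diagonal parts as $p$. Its block $p'_{i+a,j+a}$ vanishes exactly when $p_{ij}$ does; indices are taken modulo $k$.

Let $\theta$ be the indicator function of $\{1,\dots,a\}$ modulo $k$. Fix $i\not\equiv j$ and put
\[
p_t=p_{i+ta,\,j+ta},\qquad \delta_t=\theta(i+ta)-\theta(j+ta).
\]
If $\delta_t=-1$, then $p_t=p_{t-1}=0$. If $\delta_t=0$, then $p_t$ and $p_{t-1}$ vanish simultaneously.

The periodic sequence $\delta_t$ is not identically zero, since $\gcd(a,k)=1$ and a proper arc is not invariant under a nontrivial rotation. Next, we have
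\[
\theta(i)=\lfloor(i-1)/k\rfloor-\lfloor(i-1-a)/k\rfloor .
\]
The sum of $\theta(i+ta)$ over $q$ consecutive values of $t$ therefore telescopes to $\lfloor qa/k\rfloor$ or $\lceil qa/k\rceil$. So any sum of consecutive $\delta_t$ has absolute value at most $1$, and the nonzero terms alternate in sign.

Let $\delta_{t_0}$ and $\delta_{t_1}$ be successive nonzero terms. The blocks $p_{t_0},\dots,p_{t_1-1}$ vanish simultaneously. One of $\delta_{t_0},\delta_{t_1}$ equals $-1$, so they all vanish. Thus $p_{ij}=0$.

(ii) Since $N=U_+\cap wU_-w^{-1}$, we have $U_+mU_+=NmU_+$ with unique factorization. So $N\backslash U_+mU_+$ is an affine space of dimension $\dim U_+$. By (i), the stabilizer of $Nm$ in $U_+$ is trivial. Orbits of a unipotent group on an affine variety are closed, so the action is transitive. The last assertion holds because a bijective morphism of smooth connected complex varieties is an isomorphism.
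\end{proof}

\subsection{Block factorizations}
For $e=1$ the following is part of the factorization theory of \cite{FZ}; a noncommutative version is in \cite{BR}.

\begin{lemma}\label{factor}
A network $Z$ of a given type determines its parameters and satisfies \eqref{cells}.
\end{lemma}

\begin{proof}
We may assume that $\varpi=1$. We have
\[
\tau_i^-(t)=\tau_i^+(t^{-1})\,\sigma_i^-(t)\,\tau_i^+(t^{-1}).
\]
Moreover, $U_+mU_+\cdot U_+m'U_+=U_+mm'U_+$ for block monomial matrices $m,m'$ whose permutations have additive lengths. This gives $Z\in U_+Z^+U_+$. The other inclusion is obtained by transposition.

The matrix $Z\in LU_-U_+$ determines $D$, the product of its lower bridges, and the product of its upper bridges. Suppose two products of lower bridges coincide, with last parameters $t$ and $\tilde t$ at position $i$. Delete the last factor of each. The two shorter products lie in the same cell $B_+u'B_+$, where $\ell(u's_i)>\ell(u')$, and they differ by the right factor $\tau_i^-(t-\tilde t)$. Let $P_i$ be the parabolic subgroup generated by $B_+$ and $s_i$. The projection $B_+u'B_+/B_+\to GL_{ke}/P_i$ is injective, so this factor lies in $B_+$. Hence $t=\tilde t$, and we conclude by induction. The upper bridges are treated in the same way.
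\end{proof}

\end{document}
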